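\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\cEnd}{\mathcal{E}nd}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\dlog}{dlog}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{notation}{Notation}
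\newtheorem*{setup}{Setup}

\title[Noncommutative deformations of K3 surfaces]{Noncommutative deformations of K3 surfaces in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A K3 surface in odd characteristic has an equicharacteristic noncommutative deformation which is finite over its center if and only if it is not ordinary, and it always has one over a $p$-adic ring. These deformations are algebraic. They arise as degenerations of twisted K3 surfaces, and they supply the fiber at infinity of the universal supersingular twistor family.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The $2$-form of a K3 surface defines a nondegenerate Poisson bracket, so one may try to deform the functions on the surface into a noncommutative ring. In characteristic $0$ such deformations are far from algebraic. The homogeneous coordinate ring has no noncommutative graded deformation (Remark \ref{charzero}), and no noncommutative deformation of the structure sheaf is finite over its center. K3 surfaces therefore lie outside Kontsevich's construction of algebraic quantizations \cite{Kon01}, and they contribute no analogue of the quantum planes to Artin's program on noncommutative surfaces \cite{Art97}.

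In characteristic $p$ the $p$-th powers are Poisson central, which leaves room for a large center. Bezrukavnikov and Kaledin \cite{BK08} introduced the corresponding Frobenius-constant quantizations, and Bogdanova, Kubrak and Mundinger \cite{BKM22} constructed a global version for categories of sheaves. Both constructions start from a restricted structure, that is, a primitive of the symplectic form in $H^0(\Omega^1/d\cO)$. Among K3 surfaces, only the superspecial one has such a structure.

Here we determine which K3 surfaces can be deformed in this way. Let $k$ be an algebraically closed field of characteristic $p>2$, let $Y$ be a K3 surface over $k$, and let $F\colon Y\to Y^{(p)}$ be its relative Frobenius. Let $R$ be a discrete valuation ring with residue field $k$ and uniformizer $\pi$. By an \emph{algebraic quantization} of $Y$ over $R$ we mean a smooth projective $R$-scheme $\cX$ with special fiber $Y^{(p)}$, together with a noncommutative sheaf of $\cO_{\cX}$-algebras $\cA$, locally free of rank $p^2$, such that
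\[
\cA/\pi\cA\cong F_*\cO_Y .
\]

\begin{theorem}\label{main}
Let $Y$ be a K3 surface over $k$.
\begin{enumerate}
\item If $Y$ is ordinary, then every noncommutative deformation of $Y$ over $k[[t]]$ has center $k[[t]]$.
\item If $Y$ is not ordinary, then it has an algebraic quantization over the local ring of a smooth curve over $k$.
\item In either case, $Y$ has an algebraic quantization over a finite extension of $W(k)$.
\end{enumerate}
\end{theorem}

Thus $Y$ has a noncommutative deformation over $k[[t]]$ that is finite over its center exactly when it is not ordinary. This has a commutative prototype. In an equicharacteristic deformation of an ordinary K3 surface, a line bundle deforms as soon as its $p$-th power does. That fact goes back to Ogus and is a key step in Vlachos's classification of K3 surfaces with finite automorphism group \cite[Lemma 4.7]{Vla26}. In an algebraic quantization no point of $Y$ deforms, whereas modules of length $p$ do.

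The quantizations come from a good reduction theorem for twisted K3 surfaces. A Brauer class of order $p$ on the generic fiber of a smooth family need not extend, even after base change. When it does not, the twisted surface can still have a smooth limit, namely the Frobenius cover of the special fiber.

\begin{theorem}\label{reduction}
Let $R$ be an excellent Henselian discrete valuation ring with residue field $k$ and fraction field $K$ of any characteristic. Let $\cX$ be a projective K3 surface over $R$ with special fiber $Y^{(p)}$, and let $\alpha\in\Br(\cX_K)[p]$. Assume that the intersection form on $\Pic(\cX_{\overline K})/p$ has rank at least $2$. After a finite extension of $R$, either $\alpha$ extends to $\cX$, or there is an algebraic quantization $(\cX,\cA)$ of $Y$ such that $\cA_K$ is an Azumaya algebra of class $\alpha$.
\end{theorem}

Without the assumption on the Picard lattice, the same holds away from finitely many points of the special fiber, by Propositions \ref{key} and \ref{existence}. We do not treat $p=2$ or classes of order $p^2$. We also do not control the power of $\pi$ at which the first nonzero commutator appears.

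The argument is organized as follows.

In Section \ref{ordinary} we prove the first assertion of Theorem \ref{main}, by applying the Cartier operator to $p$-th powers of Hamiltonian vector fields.

Section \ref{degenerations} contains the key step. Kato's refined Swan conductor \cite{Kat89}, used as in the work of Bright and Newton \cite{BN23}, shows that the maximal order of a non-extendable class reduces to a subalgebra of $F_*\cO_Y$. A comparison of Euler characteristics shows that the reduction is all of $F_*\cO_Y$ when the Azumaya algebra is rigid.

In Section \ref{construction} we produce rigid Azumaya algebras whose classes do not extend, and we deduce Theorem \ref{reduction} and the rest of Theorem \ref{main}.

In Section \ref{note} we turn to the supersingular twistor lines of Bragg and Lieblich, who asked for an interpretation of the missing fiber at infinity \cite[Introduction]{BL18}. We give one for the universal family of gerbes. Twistor lines also underlie Zou's proof of unirationality in Artin invariant at most $9$ \cite{Zou26}. The case of Artin invariant $10$ remains open, and our results do not settle it.

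\section{Preliminaries}

\begin{notation}
The field $k$ is algebraically closed of characteristic $p>2$. Every K3 surface $X$ over $k$ is of the form $Y^{(p)}$, where the K3 surface $Y$ is the normalization of $X$ in $k(X)^{1/p}$. The two surfaces have the same height. Cohomology with coefficients in $\mu_p$ is flat cohomology.
\end{notation}

\subsection{Flat cohomology of K3 surfaces}

Let $Z$ be a K3 surface over an algebraically closed field of characteristic $0$ or $p$. The Kummer sequence gives
\[
0\to \Pic(Z)/p\to H^2(Z,\mu_p)\to \Br(Z)[p]\to 0 .
\]
The intersection form on $\Pic(Z)/p$ extends to a quadratic form
\[
q\colon H^2(Z,\mu_p)\to\Fp .
\]
In characteristic $0$ it is the cup square. In characteristic $p$ we use the map
\[
\dlog\colon H^2(Z,\mu_p)=H^1_{\text{\'et}}(Z,\cO^\times/\cO^{\times p})\to H^1(Z,\Omega^1_Z)
\]
and let $q(c)$ be the trace of $(\dlog c)^2\in H^2(Z,\Omega^2_Z)$. This lies in $\Fp$, because it comes from the cohomology of logarithmic $2$-forms \cite{Mil76}.

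\begin{proposition}\label{flat}
Let $Z$ be as above.
\begin{enumerate}
\item In characteristic $0$, the space $H^2(Z,\mu_p)$ has dimension $22$ and $q$ is nondegenerate.
\item If $Z$ has finite height $h$, then $H^2(Z,\mu_p)$ has dimension $22-2h$. If $Z$ is ordinary, then $q$ is nondegenerate.
\item If $Z$ is supersingular, with structure morphism $f$, then $R^2f_*\mu_p$ is a smooth group scheme whose connected components are affine lines. Each of them carries a universal class in $H^2(Z\times\mathbb A^1,\mu_p)$.
\end{enumerate}
\end{proposition}

The first statement is Poincar\'e duality. The dimension in the second follows from \cite[II.7.2]{Ill79}. Nondegeneracy holds because, for ordinary $Z$, the map $\dlog$ sends a basis of $H^2(Z,\mu_p)$ to a basis of $H^1(Z,\Omega^1_Z)$ \cite[Proposition 7.3]{BK86}. The third statement is \cite[Proposition 2.2.4]{BL18} and the discussion following it.

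An Azumaya algebra $\cB$ of degree $p$ has a class $c(\cB)\in H^2(Z,\mu_p)$, the coboundary of its $\mathrm{PGL}_p$-torsor, which lifts its Brauer class. The algebras of class $c$ are the algebras $\cEnd(E)$, where $E$ is a locally free twisted sheaf of rank $p$ with trivial determinant on the $\mu_p$-gerbe of $c$. We refer to \cite{Lie07} for twisted sheaves. The reduced trace makes $\cB$ self-dual, so $c_1(\cB)=0$.

\subsection{The refined Swan conductor}

\begin{setup}
Let $R$ be an excellent discrete valuation ring with residue field $k$, uniformizer $\pi$ and fraction field $K$. Let $\cX$ be a projective K3 surface over $R$ with special fiber $X=Y^{(p)}$. Let $\xi$ be the generic point of $X$, and let $L$ be the completion of the function field of $\cX$ at $\xi$. The field $L$ has uniformizer $\pi$ and residue field $k(X)$.
\end{setup}

\begin{theorem}[Kato]\label{kato}
A class $\alpha\in\Br(L)[p]$ has a Swan conductor $n\geq0$. If $n>0$, it also has a nonzero refined Swan conductor $(\varphi,\psi)\in\Omega^2_{k(X)}\oplus\Omega^1_{k(X)}$ with respect to $\pi$. They have the following properties.
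\begin{enumerate}
\item If $n=0$, then $\alpha$ is split by an unramified extension of $L$.
\item If $n>0$ and $\alpha$ comes from $\Br(\cX_K)$, then $\varphi$ and $\psi$ are regular on $X$.
\item Assume $n>0$ and $\psi=0$. Let $L'/L$ be a finite extension with separable residue field extension, and write $\pi=a\pi'^e$, where $\pi'$ is a uniformizer of $L'$ and $a$ is a unit. Then $\alpha_{L'}$ has Swan conductor $en$ and refined Swan conductor $(\bar a^{-n}\varphi,0)$. In particular, $\alpha_{L'}\neq0$.
\end{enumerate}
\end{theorem}

The refined Swan conductor is constructed in \cite[Theorem 5.1 and Corollary 5.2]{Kat89}. The first two properties are \cite[Proposition 6.1 and Theorem 7.1]{Kat89}. For the third, recall that when $\psi=0$ the defining identity reads $\{\alpha,1+\pi^nT\}=\lambda(T\varphi)$, with $\lambda$ functorial in the field. One restricts it to $L'$ and substitutes $a^{-n}T$ for $T$. The form $\varphi$ stays nonzero over a separable extension. See also \cite[Section 2]{BN23}.

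\begin{definition}
A class in $\Br(\cX_K)$ is \emph{wild} if there is no finite extension $R'$ of the Henselization of $R$ for which it extends to $\cX_{R'}$.
\end{definition}

\begin{lemma}\label{extend}
If the Brauer class of $c\in H^2(\cX_K,\mu_p)$ extends to $\cX$, then so does $c$.
\end{lemma}

\begin{proof}
Since $\cX$ is regular, $\Br(\cX)$ injects into $\Br(\cX_K)$. The extended Brauer class is therefore killed by $p$, and it lifts to $H^2(\cX,\mu_p)$. On $\cX_K$ this lift differs from $c$ by the class of a line bundle, and line bundles extend to $\cX$.
\end{proof}

\section{Ordinary K3 surfaces}\label{ordinary}

A \emph{deformation} of $Y$ over $k[[t]]$ is a $t$-torsion-free, $t$-adically complete sheaf $\cA$ of associative $k[[t]]$-algebras on $Y$, with an isomorphism $\cA/t\cA\cong\cO_Y$. For an affine open $V\subseteq Y$ we have $\cA(V)/t\cA(V)=\cO_Y(V)$. The first assertion of Theorem \ref{main} is the following statement.

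\begin{proposition}\label{center}
Let $Y$ be an ordinary K3 surface and $\cA$ a noncommutative deformation of $Y$ over $k[[t]]$. Then $\cA(V)$ has center $k[[t]]$ for every nonempty affine open $V\subseteq Y$.
\end{proposition}

Let $m\geq 1$ be the largest integer such that $\cA/t^m\cA$ is commutative. The reduction of $t^{-m}[a,b]$ modulo $t$ is a nonzero alternating biderivation $\{\ ,\ \}$ of $\cO_Y$. Since $\bigwedge^2T_Y$ is trivial, it is the inverse of a nowhere vanishing $2$-form $\omega$. We use $\omega$ to identify vector fields with $1$-forms, so that $H_x=\{x,-\}$ corresponds to $dx$. Let $C$ be the Cartier operator, and write $C\omega=\mu\omega$ with $\mu\in k$. By Serre duality, $Y$ is ordinary if and only if $\mu\neq0$.

\begin{lemma}[cf.\ \cite{BK08}]\label{cartier}
Let $x\in k(Y)$ satisfy $dx\neq0$, and let $\theta_j$ be the $1$-form corresponding to $H_x^{p^j}$. Then each $\theta_j$ is closed, $C\theta_0=0$, and $C\theta_j=\mu\theta_{j-1}$ for $j\geq1$.
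\end{lemma}

\begin{proof}
Complete $x$ to a $p$-basis $x,y$ of $k(Y)$, and write
\[
\omega=g\,dx\wedge dy,\qquad g=\sum_{0\leq r,s<p}g_{rs}^px^ry^s .
\]
Then $H_x=g^{-1}\partial_y$ and $\mu=g^{-1}g_{p-1,p-1}$. The identity $(hD)^p=h^pD^p-hD^{p-1}(h^{p-1})D$ for derivations \cite[Section 5]{Katz70} gives $H_x^p=\lambda H_x$, where
\[
\lambda=-g^{-p}\partial_y^{p-1}g=g^{-p}\sum_r g_{r,p-1}^px^r .
\]
In particular $\partial_y\lambda=0$ and $C(\lambda\,dx)=\mu\,dx$. As $H_x$ kills $\lambda$, we obtain
\[
\theta_j=\lambda^{1+p+\dots+p^{j-1}}dx .
\]
This form is closed, and the $p^{-1}$-linearity of $C$ gives the stated formulas.
\end{proof}

\begin{proof}[Proof of Proposition \ref{center}]
A nonconstant element of $\cO_Y(V)$ can be written as $x^{p^j}$, with $x\in\cO_Y(V)$ and $dx\neq0$. By successive approximation, every $a\in\cA(V)$ thus has an expansion
\[
a=a_0+\sum_{i\in I}t^i\,b_i^{p^{j_i}},
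\]
where $a_0\in k[[t]]$, the set $I$ consists of nonnegative integers, and the reduction $x_i$ of $b_i\in\cA(V)$ satisfies $dx_i\neq0$. We assume that $I$ is nonempty and show that $a$ is not central.

In characteristic $p$ we have $\ad(b^{p^j})=\ad(b)^{p^j}$. Let $N$ be the minimum of the numbers $i+mp^{j_i}$, and let $I_0\subseteq I$ be the finite set on which it is attained. Then $\ad(a)$ is divisible by $t^N$, and
\[
t^{-N}\ad(a)\equiv\sum_{i\in I_0}H_{x_i}^{p^{j_i}}\pmod t .
\]
The exponents $j_i$ for $i\in I_0$ are pairwise distinct. Let $j=j_{i_0}$ be the largest, and apply $C^j$ to the $1$-form corresponding to the right-hand side. By Lemma \ref{cartier}, the terms with $i\neq i_0$ are killed. Since $\mu\neq0$, the remaining term becomes a nonzero multiple of $dx_{i_0}$. Hence $\ad(a)\neq0$.
\end{proof}

\section{Degenerations of Azumaya algebras}\label{degenerations}

We return to the Setup. An Azumaya algebra $\cB$ on a K3 surface will be called \emph{rigid} if $\chi(\cB)=2$. All of our quantizations are obtained from the next result.

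\begin{proposition}\label{key}
Let $\cB$ be an Azumaya algebra of degree $p$ on $\cX_K$ whose Brauer class is wild. Then $\cB$ extends to an $R$-flat coherent $\cO_{\cX}$-algebra $\cA$ such that $\cA/\pi\cA$ is a subalgebra of $F_*\cO_Y$ of finite colength $2-\chi(\cB)$. If $\cB$ is rigid, then $(\cX,\cA)$ is an algebraic quantization of $Y$.
\end{proposition}

We first work at the generic point of the special fiber. Let $B$ be the generic stalk of $\cB$, and let $D$ be its base change to $L$.

\begin{lemma}\label{residue}
The algebra $D$ is a division algebra, and its valuation ring $\cO_D$ satisfies $\cO_D/\pi\cO_D\cong k(X)^{1/p}$ as $k(X)$-algebras.
\end{lemma}

\begin{proof}
Let $\alpha$ be the Brauer class of $\cB$, and let $n$ be the Swan conductor of $\alpha_L$. Suppose that $n=0$. By Theorem \ref{kato}(1), the class $\alpha_L$ has a residue in $H^1(k(X),\mathbb Z/p)$. Base change to $R'=R[\pi^{1/p}]$ multiplies this residue by $p$, so $\alpha$ becomes unramified at $\xi$. By purity \cite{Ces19}, it then extends to $\cX_{R'}$. This contradicts wildness, so $n>0$.

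We have $H^0(X,\Omega^1_X)=0$ by \cite{RS76}, so $\psi=0$ by Theorem \ref{kato}(2). Theorem \ref{kato}(3) now gives:
\begin{itemize}
\item[$(*)$] No finite extension of $L$ with separable residue field extension splits $D$.
\end{itemize}
In particular $D$ is not split. Having prime degree, it is a division algebra. Every element of $D\setminus L$ generates a subfield of degree $p$, and such a subfield splits $D$.

Let $e$ be the ramification index of $D$ and $\overline D$ its residue division ring. Since $L$ is complete and discretely valued, we have $e\cdot[\overline D:k(X)]=p^2$. If $e>1$, a uniformizer of $D$ generates a totally ramified subfield of degree $p$, contradicting $(*)$. Therefore $e=1$, and $\overline D=\cO_D/\pi\cO_D$ has dimension $p^2$ over $k(X)$.

Let $\bar a\in\overline D\setminus k(X)$, and lift it to $a\in\cO_D$. The field $L(a)$ has degree $p$, so its residue field is $k(X)(\bar a)$, which has degree $p$ over $k(X)$. By $(*)$ this extension is inseparable. Thus $\bar a^p\in k(X)$ for all $\bar a\in\overline D$. By the Noether--Jacobson theorem, a finite-dimensional noncommutative division algebra contains a noncentral element that is separable over the center. So $\overline D$ is commutative, and it embeds into $k(X)^{1/p}$. Both fields have degree $p^2$ over $k(X)$, so they coincide.
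\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
The ring $\Delta=B\cap\cO_D$ is a free $\cO_{\cX,\xi}$-module of rank $p^2$ with completion $\cO_D$. Let $\iota\colon\cX_K\to\cX$ be the inclusion, and let $\cA\subseteq\iota_*\cB$ be the subsheaf of sections whose germ in $B$ lies in $\Delta$. It is a quasi-coherent, $R$-flat sheaf of algebras extending $\cB$. To see that it is coherent, choose a coherent reflexive extension $\mathcal G\subseteq\iota_*\cB$ of $\cB$. For large $N$ we have $\Delta\subseteq\pi^{-N}\mathcal G_\xi$. Sections of a reflexive sheaf are detected in codimension one, so $\cA\subseteq\pi^{-N}\mathcal G$.

Since $\pi$ is invertible on $\iota_*\cB$, we have $\cA\cap\pi\Delta=\pi\cA$. Hence $\cA_0=\cA/\pi\cA$ embeds into the constant sheaf $\Delta/\pi\Delta$, which is $k(X)^{1/p}$ by Lemma \ref{residue}. A coherent algebra is integral over $\cO_X$, so
\[
\cA_0\subseteq F_*\cO_Y .
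\]

We compare Hilbert polynomials with respect to an ample line bundle $H$ on $\cX$. By flatness, Riemann--Roch and $c_1(\cB)=0$,
\[
\chi(X,\cA_0\otimes H^{n})=\chi(\cX_K,\cB\otimes H^n)=\tfrac12p^2n^2(H\cdot H)+\chi(\cB).
\]
Since $F$ has degree $p^2$ and $Y$ is a K3 surface,
\[
\chi(X,F_*\cO_Y\otimes H^n)=\chi(Y,F^*H^n)=\tfrac12p^2n^2(H\cdot H)+2 .
\]
So $F_*\cO_Y/\cA_0$ has finite length $2-\chi(\cB)$.

If $\cB$ is rigid, then $\cA_0=F_*\cO_Y$, which is locally free. As $\cA$ is $R$-flat, it is locally free too. It is noncommutative because $\cB$ is.
\end{proof}

\section{Constructing rigid Azumaya algebras}\label{construction}

To apply Proposition \ref{key} we need wild classes that are represented by rigid algebras. We first show that rigidity is governed by the quadratic form $q$. We then use $q$ again to find wild classes.

\subsection{Euler characteristics}

\begin{lemma}\label{chi}
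Let $Z$ be a K3 surface over an algebraically closed field of characteristic $0$ or $p$, and let $\cB$ be an Azumaya algebra of degree $p$ on $Z$. Then
\[
\chi(\cB)\equiv-q(c(\cB))\pmod p .
\]
If the Brauer class of $\cB$ is nonzero, then $\chi(\cB)\leq2$.
\end{lemma}

\begin{proof}
By Riemann--Roch, $\chi(\cB)=2p^2+\ch_2(\cB)$. In characteristic $0$ we may work over $\mathbb C$. Since $H^3(Z,\mathbb Z)=0$, the algebra $\cB$ is topologically $\cEnd(V)$ for a complex vector bundle $V$ of rank $p$ with $c_1(V)\equiv\pm c(\cB)$ modulo $p$. The congruence follows from $\ch_2(\cB)=2p\ch_2(V)-c_1(V)^2$.

In characteristic $p$, let $a\in H^1(Z,\Omega^1_Z\otimes\cB/\cO_Z)$ be the Atiyah class of the $\mathrm{PGL}_p$-torsor. The vector bundle $\cB$ has Atiyah class $\ad(a)$, so $2\ch_2(\cB)$ is computed modulo $p$ by $\tr(\ad(a)^2)$. On $\mathfrak{gl}_p$ we have
\[
\tr(\ad x\circ\ad y)=2p\tr(xy)-2\tr(x)\tr(y)=-2\tr(x)\tr(y),
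\]
and the trace factors through $\mathfrak{pgl}_p$. If $g_{ij}$ are lifts to $\mathrm{GL}_p$ of the transition functions, then $\tr(a)$ is represented by $\dlog\det g_{ij}$. So $\tr(a)=\pm\dlog c(\cB)$. As $p$ is odd, the congruence follows.

If the Brauer class is nonzero, the generic stalk of $\cB$ is a division algebra. Then $H^0(Z,\cB)$ is a finite-dimensional domain over an algebraically closed field, so $h^0(\cB)=1$. By self-duality $h^2(\cB)=1$.
\end{proof}

\begin{lemma}\label{specialize}
Let $\cZ$ be a projective K3 surface over a complete discrete valuation ring with algebraically closed residue field, and let $c\in H^2(\cZ,\mu_p)$. Let $\cB$ be an Azumaya algebra of degree $p$ and class $c$ on the geometric generic fiber. Then the special fiber carries an Azumaya algebra $\cB_0$ of degree $p$ and class $c$ with $\chi(\cB_0)=\chi(\cB)+2p\ell$ for some $\ell\geq0$.
\end{lemma}

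\begin{proof}
After a finite extension, we may write $\cB=\cEnd(E)$ for a twisted sheaf $E$ on the generic fiber with trivial determinant. Extend $E$ to a reflexive twisted sheaf $\cE$ on the gerbe of $c$. Its determinant is trivial, because the special fiber is an irreducible principal divisor. Its restriction $E_0$ to the special fiber is torsion-free, and $\chi(E_0,E_0)=\chi(E,E)$. The double dual $E_0^{\vee\vee}$ is locally free. If $E_0^{\vee\vee}/E_0$ has length $\ell$, then $\chi(E_0^{\vee\vee},E_0^{\vee\vee})=\chi(E_0,E_0)+2p\ell$. Take $\cB_0=\cEnd(E_0^{\vee\vee})$.
\end{proof}

We combine these lemmas with two known theorems. The first is the existence of stable twisted sheaves with Mukai vector $(p,\zeta,s)$.

\begin{theorem}[{\cite[Theorem 3.16]{Yos06}}]\label{yoshioka}
Let $Z$ be a complex projective K3 surface. Let $\zeta\in H^2(Z,\mathbb Z)$ be a class not divisible by $p$, and let $s$ be an integer with $\zeta^2-2ps\geq-2$. Then the $\mu_p$-gerbe of $\zeta\bmod p$ carries a torsion-free twisted sheaf $E$ of rank $p$ with trivial determinant and $\chi(E,E)=2ps-\zeta^2$.
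\end{theorem}

\begin{theorem}[{\cite[Theorem 1.3]{Bra23}}]\label{bragg}
Let $Z$ be a K3 surface over an algebraically closed field of characteristic $p$, and let $c\in H^2(Z,\mu_p)$. Then $Z$, the class $c$ and an ample line bundle lift together to a discrete valuation ring of characteristic $0$ with the same residue field.
\end{theorem}

\begin{proposition}\label{existence}
\leavevmode
\begin{enumerate}
\item Let $\cZ$ and $c$ be as in Lemma \ref{specialize}, with residue characteristic $p$. Then $q(c)$ takes the same value on both geometric fibers.
\item Let $Z$ be as in Lemma \ref{chi}. Every $c\in H^2(Z,\mu_p)$ is the class of an Azumaya algebra of degree $p$. If $q(c)=-2$ and the Brauer class of $c$ is nonzero, the algebra can be chosen to be rigid.
\end{enumerate}
\end{proposition}

\begin{proof}
We start with (2) in characteristic $0$, where we may work over $\mathbb C$. For $c=0$ take a matrix algebra. Otherwise lift $c$ to an integral class $\zeta$, and take $\cB=\cEnd(E^{\vee\vee})$ with $E$ as in Theorem \ref{yoshioka}. Suppose that $q(c)=-2$. Since $\zeta^2$ is even and $p$ is odd, we can choose $s$ with $\zeta^2-2ps=-2$. Then $\chi(\cB)\geq\chi(E,E)=2$. If the Brauer class is nonzero, equality holds by Lemma \ref{chi}.

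Next we prove (1). In mixed characteristic, represent $c$ on the geometric generic fiber by an algebra $\cB$, as we now may. Lemma \ref{specialize} gives $\chi(\cB_0)\equiv\chi(\cB)$ modulo $p$, and Lemma \ref{chi} concludes. In equal characteristic, $\dlog c$ is defined in relative Hodge cohomology, and its square is an element of the base ring. This element lies in $\Fp$ by its value on the generic fiber, so it equals its reduction.

Finally we prove (2) in characteristic $p$. Lift $(Z,c)$ by Theorem \ref{bragg}. By (1), the value $q(c)$ is unchanged. Choose $\cB$ on the geometric generic fiber as above, and apply Lemma \ref{specialize}. If $q(c)=-2$, we get $\chi(\cB_0)\geq\chi(\cB)\geq2$. If moreover the Brauer class on $Z$ is nonzero, then $\chi(\cB_0)=2$ by Lemma \ref{chi}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{reduction}]
We may assume that $\alpha$ is wild. Then it is nonzero on $\cX_{\overline K}$. Lift it to $c\in H^2(\cX_{\overline K},\mu_p)$, and choose a nondegenerate plane $P\subseteq\Pic(\cX_{\overline K})/p$. The plane $P$ is an orthogonal summand of $H^2(\cX_{\overline K},\mu_p)$, and $q$ takes every value in $\Fp$ on it. After adding an element of $P$ to $c$, we may therefore assume $q(c)=-2$. Proposition \ref{existence} provides a rigid algebra of class $c$. It is defined, and has Brauer class $\alpha$, over a finite extension of $K$. Proposition \ref{key} applies to it.
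\end{proof}

\subsection{Wild classes}

\begin{proposition}\label{wild}
In the Setup, assume that $R$ is Henselian and that one of the following holds:
\begin{enumerate}
\item $K$ has characteristic $0$;
\item $K$ has characteristic $p$, the generic fiber is ordinary, and $X$ has finite height $h\geq2$.
\end{enumerate}
After a finite extension of $R$, there is a class $c\in H^2(\cX_K,\mu_p)$ with $q(c)=-2$ whose Brauer class is wild.
\end{proposition}

\begin{proof}
By Proposition \ref{flat}, the quadratic space $V=H^2(\cX_{\overline K},\mu_p)$ is nondegenerate of dimension $r$, where $r=22$ in the first case and $r=20$ in the second. Let $V^0\subseteq V$ be the subspace of classes that extend to $\cX_{R'}$ for some finite extension $R'$. By Lemma \ref{extend}, every class outside $V^0$ has a wild Brauer class.

Suppose that $V^0=V$. Extend a basis of $V$ over a common finite extension, and restrict it to classes $c_1,\dots,c_r\in H^2(X,\mu_p)$. Apply Proposition \ref{existence}(1) to the extended classes and their pairwise sums. It shows that the Gram matrix of $c_1,\dots,c_r$ is nondegenerate. In the first case this is impossible, since it is the Gram matrix of $22$ vectors in the $20$-dimensional space $H^1(X,\Omega^1_X)$. In the second case it is impossible because $H^2(X,\mu_p)$ has dimension $22-2h<20$. Hence $V^0\neq V$.

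The vectors with $q=-2$ form a nonempty set stable under $\mathrm O(V)$. This group acts irreducibly on $V$, so these vectors span $V$, and one of them lies outside $V^0$.
\end{proof}

For a supersingular surface there is no need to deform the surface at all. Let $X$ be supersingular. The form on $\Pic(X)/p$ has rank $22-2\sigma\geq2$, where $\sigma\leq10$ is the Artin invariant. So there is a line bundle $M$ with $M\cdot M\equiv-2\pmod p$. Let $\mathbb A^1=\Spec k[u]$ be the connected component of $R^2f_*\mu_p$ containing the class of $M$, and let $\gamma\in H^2(X\times\mathbb A^1,\mu_p)$ be its universal class.

\begin{proposition}\label{infinity}
On the geometric generic fiber of $X\times\mathbb A^1\to\mathbb A^1$ we have $q(\gamma)=-2$. The Brauer class of $\gamma$ is wild with respect to the local ring of $\mathbb P^1$ at $\infty$.
\end{proposition}

\begin{proof}
The first claim follows from Proposition \ref{existence}(1), by specializing to the point given by $M$. Suppose that the Brauer class extends over a finite extension $R'$ of the Henselian local ring at $\infty$. By Lemma \ref{extend}, so does $\gamma$. This defines an $R'$-point of $R^2f_*\mu_p$ lying over the generic point of $\mathbb A^1$. As $\Spec R'$ is connected, it maps into $\mathbb A^1$. Hence $u\in R'$, which is absurd.
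\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The first assertion is Proposition \ref{center}. For the others, put $X=Y^{(p)}$. It suffices to find a family $\cX$ as in the Setup, together with a class $c$ on its generic fiber such that $q(c)=-2$ and the Brauer class of $c$ is wild. Indeed, after a finite extension Proposition \ref{existence} gives a rigid algebra of class $c$, and Proposition \ref{key} turns it into an algebraic quantization.

For the third assertion, take a projective lift of $X$ over a finite extension of $W(k)$ \cite{Del81}, and apply Proposition \ref{wild}(1).

For the second, use Proposition \ref{infinity} if $X$ is supersingular. Otherwise $X$ has finite height $h\geq2$. Choose a primitive polarization. In the moduli stack of polarized K3 surfaces over $k$, the non-ordinary locus has codimension one at this point \cite{vdGK00,Ogu01}. So $X$ is a fiber of a projective family over a smooth curve with ordinary generic fiber. Apply Proposition \ref{wild}(2) over the Henselian local ring of the curve. In both cases the resulting base ring is the Henselization of the local ring of a smooth curve, and the quantization descends to an \'etale neighborhood.
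\end{proof}

\section{A note on twistor lines and coordinate rings}\label{note}

For a supersingular K3 surface $X=Y^{(p)}$, the family of gerbes over $\mathbb A^1$ defined by $\gamma$ is a universal twistor family in the sense of \cite{BL18}. By Proposition \ref{infinity} it does not extend over $\infty$ as a family of gerbes. It does extend as a family of noncommutative surfaces, and no base change is needed.

\begin{theorem}\label{twistor}
There are a Zariski open neighborhood $S\subseteq\mathbb P^1$ of $\infty$ and a locally free sheaf of algebras $\cA$ on $X\times S$ with the following properties. Over $S\setminus\{\infty\}$ it is an Azumaya algebra of degree $p$ and class $\gamma$, and its fiber over $\infty$ is $F_*\cO_Y$.
\end{theorem}

\begin{proof}
By Propositions \ref{key} and \ref{infinity} and spreading out, it is enough to find a rigid algebra of class $\gamma$ over $K=k(u)$ itself. Consider the stack over $K$ of locally free $\gamma$-twisted sheaves $E$ of rank $p$, with geometrically trivial determinant and $\chi(E,E)=2$. It is nonempty by Proposition \ref{existence}. By the proof of Lemma \ref{chi}, such sheaves are simple and satisfy $\Ext^1(E,E)=0$. The stack is therefore a $\mathbb G_m$-gerbe over an \'etale $K$-scheme.

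Let $E$ and $E'$ be two objects over $\overline K$. They have the same rational Chern classes, so $\chi(E,E')=2$. By Serre duality there is a nonzero map in one direction. It is generically an isomorphism, since the Brauer class has index $p$. It is then an isomorphism, since both determinants are trivial. Thus the \'etale scheme is $\Spec K$. The gerbe is trivial by Tsen's theorem, so $E$ is defined over $K$.
\end{proof}

In other words, the fiber of the twistor family at infinity is the untwisted K3 surface $Y$, and the nearby twisted surfaces are noncommutative deformations of it. For the superspecial surface, this should be compared with the family of categories over $\mathbb P^1$ in \cite{BKM22}.

Algebraic quantizations also give noncommutative projective surfaces in the sense of graded rings.

\begin{cor}\label{rings}
Let $Y$ be a non-ordinary K3 surface over $k$. For some ample line bundle $N$ on $Y$, the ring $\bigoplus_{n\geq0}H^0(Y,N^n)$ is the special fiber of a flat family of graded algebras over the local ring of a smooth curve, whose generic fiber is a noncommutative Noetherian domain finite over its center. Over a finite extension of $W(k)$, the same holds for every K3 surface $Y$.
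\end{cor}

\begin{proof}
Let $(\cX,\cA)$ be an algebraic quantization from Theorem \ref{main}. Let $H$ be ample on $\cX$, and put $N=F^*H$. The algebra $\bigoplus_{n\geq 0}H^0(\cX,\cA\otimes H^n)$ is $R$-flat and finite over the section ring of $H$, hence Noetherian. It is a noncommutative domain, because its graded quotient ring is, in degree zero, the generic stalk of $\cA$, a division algebra of degree $p$. Its special fiber is the section ring of $N$, because $H^1(Y,N^n)=0$ for all $n\geq0$ \cite[Chapter 2]{Huy16}.
\end{proof}

\begin{remark}\label{charzero}
Corollary \ref{rings} has no analogue for a K3 surface $Y$ in characteristic $0$. The first nonzero commutator of a graded deformation would give a nonzero section of $\bigwedge^2\mathrm{At}(N)$, where $\mathrm{At}(N)$ is the Atiyah algebra of $N$. This bundle is an extension of $\bigwedge^2T_Y$ by $T_Y$. The connecting map $H^0(Y,\bigwedge^2T_Y)\to H^1(Y,T_Y)$ is contraction with $c_1(N)\in H^1(Y,\Omega^1_Y)$, which is nonzero. Since $H^0(Y,T_Y)=0$, there is no such section. In characteristic $p$ the obstruction disappears, because $N=F^*H$ is a $p$-th power.
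\end{remark}

\begin{thebibliography}{vdGK00}

\bibitem[Art97]{Art97} M. Artin, \emph{Some problems on three-dimensional graded domains}, Representation theory and algebraic geometry, London Math. Soc. Lecture Note Ser. 238, 1997.

\bibitem[BK08]{BK08} R. Bezrukavnikov and D. Kaledin, \emph{Fedosov quantization in positive characteristic}, J. Amer. Math. Soc. 21 (2008).

\bibitem[BK86]{BK86} S. Bloch and K. Kato, \emph{$p$-adic \'etale cohomology}, Publ. Math. IH\'ES 63 (1986).

\bibitem[BKM22]{BKM22} E. Bogdanova, D. Kubrak and J. Mundinger, \emph{The canonical global quantization of symplectic varieties in characteristic $p$}, arXiv preprint, 2022.

\bibitem[Bra23]{Bra23} D. Bragg, \emph{Lifts of twisted K3 surfaces to characteristic 0}, Int. Math. Res. Not. (2023).

\bibitem[BL18]{BL18} D. Bragg and M. Lieblich, \emph{Twistor spaces for supersingular K3 surfaces}, arXiv:1804.07282.

\bibitem[BN23]{BN23} M. Bright and R. Newton, \emph{Evaluating the wild Brauer group}, Invent. Math. 234 (2023).

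\bibitem[\v Ces19]{Ces19} K. \v Cesnavi\v cius, \emph{Purity for the Brauer group}, Duke Math. J. 168 (2019).

\bibitem[Del81]{Del81} P. Deligne, \emph{Rel\`evement des surfaces K3 en caract\'eristique nulle}, Surfaces alg\'ebriques, Lecture Notes in Math. 868, 1981.

\bibitem[vdGK00]{vdGK00} G. van der Geer and T. Katsura, \emph{On a stratification of the moduli of K3 surfaces}, J. Eur. Math. Soc. 2 (2000).

\bibitem[Huy16]{Huy16} D. Huybrechts, \emph{Lectures on K3 surfaces}, Cambridge University Press, 2016.

\bibitem[Ill79]{Ill79} L. Illusie, \emph{Complexe de de Rham--Witt et cohomologie cristalline}, Ann. Sci. \'Ecole Norm. Sup. 12 (1979).

\bibitem[Kat89]{Kat89} K. Kato, \emph{Swan conductors for characters of degree one in the imperfect residue field case}, Contemp. Math. 83, 1989.

\bibitem[Katz70]{Katz70} N. Katz, \emph{Nilpotent connections and the monodromy theorem}, Publ. Math. IH\'ES 39 (1970).

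\bibitem[Kon01]{Kon01} M. Kontsevich, \emph{Deformation quantization of algebraic varieties}, Lett. Math. Phys. 56 (2001).

\bibitem[Lie07]{Lie07} M. Lieblich, \emph{Moduli of twisted sheaves}, Duke Math. J. 138 (2007).

\bibitem[Mil76]{Mil76} J. S. Milne, \emph{Duality in the flat cohomology of a surface}, Ann. Sci. \'Ecole Norm. Sup. 9 (1976).

\bibitem[Ogu01]{Ogu01} A. Ogus, \emph{Singularities of the height strata in the moduli of K3 surfaces}, Moduli of abelian varieties, Progr. Math. 195, 2001.

\bibitem[RS76]{RS76} A. N. Rudakov and I. R. Shafarevich, \emph{Inseparable morphisms of algebraic surfaces}, Izv. Akad. Nauk SSSR Ser. Mat. 40 (1976).

\bibitem[Vla26]{Vla26} A. Vlachos, \emph{K3 surfaces with finite automorphism group in positive characteristic}, arXiv preprint, 2026.

\bibitem[Yos06]{Yos06} K. Yoshioka, \emph{Moduli spaces of twisted sheaves on a projective variety}, Moduli spaces and arithmetic geometry, Adv. Stud. Pure Math. 45, 2006.

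\bibitem[Zou26]{Zou26} H. Zou, \emph{Rational multisections and unirationality of supersingular K3 surfaces}, arXiv:2611.26115.

\end{thebibliography}

\end{document}
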